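\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{tikz-cd}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Frobenius rescaling, heights, and\\ unlikely intersections in Carlitz modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an irreducible curve in a power of the Carlitz module has only finitely many points satisfying two independent Carlitz relations, unless some relation holds on the whole curve. This was conjectured by Brownawell and Masser, who proved it in dimension three. Our proof applies in every dimension, over every finite field of constants and every algebraically closed base field.

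We treat Frobenius as a skew variable, rescale part of the coordinates by a large power of it, and compare leading terms, in the spirit of Pendavingh's work on algebraic matroids. This gives a lower bound for heights which is uniform in the relations.
\end{abstract}

\maketitle

\section{Introduction}
Let $q$ be a power of a prime $p$, let $A:=\F_q[t]$, and let $K$ be an algebraically closed field containing $\F_q$ and an element $\theta$ transcendental over $\F_q$. The {\em Carlitz module} is the $\F_q$-vector space $K$ with the action $a\mapsto\phi_a$ of $A$ given by
$$\phi_t(y)=\theta y+y^q.$$
For $a\in A^n$ and $x\in K^n$ we write $\phi_a(x):=\sum_j\phi_{a_j}(x_j)$, and we call $a$ a {\em relation} of $x$ if $\phi_a(x)=0$. Such relations are the function field counterpart of multiplicative relations $x_1^{a_1}\cdots x_n^{a_n}=1$.

A point on a curve has one degree of freedom, so one expects to be able to impose one relation on it, but not two. For multiplicative relations over $\overline{\mathbb{Q}}$, Bombieri, Masser, and Zannier \cite{BMZ99} confirmed this for curves not contained in a translate of a proper subtorus. Maurin \cite{Mau08} obtained the definitive statement, the Zilber--Pink conjecture for curves in tori, and a second proof was given in \cite{BHMZ10}. Masser \cite{Mas14} began the study of such questions in characteristic $p$. He and Brownawell then considered additive groups, first with the action of Frobenius \cite{BM17} and next with the Carlitz action \cite{BM22}. In the latter case they proposed, for $q=p$, the exact analogue of Maurin's theorem.

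\begin{conjecture}[Brownawell and Masser]\label{conj:BM}
Let $C\subseteq K^n$ be an irreducible curve such that no nonzero $a\in A^n$ is a relation of all points of $C$. Then only finitely many points of $C$ have two linearly independent relations.
\end{conjecture}

They proved this in dimension three, by means of a height bound of Dobrowolski type over cyclotomic function fields. We know of no earlier proof for any $n\geq4$. The conjecture includes, for curves in Carlitz modules, the statements of Manin--Mumford and Mordell--Lang type proposed by Denis \cite{Den92}. The first of these is a theorem of Scanlon \cite{Sca02}, and cases of the second are due to Ghioca \cite{Ghi05} and to Ghioca and Tucker \cite{GT08}.

In this paper, we prove Conjecture \ref{conj:BM} for all $n$, $q$, and $K$ (Theorem \ref{thm:BM}). We derive it from a stronger result, Theorem \ref{thm:height}, which also excludes relations that hold only approximately, and modulo a submodule of finite rank.

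The method has a parallel in the theory of algebraic matroids. Pendavingh \cite{Pen18} attaches to the irreducible polynomial of each circuit a vector of monomials in a skew variable $T$, which stands for $y\mapsto y^p$. Applying a separate power of Frobenius to each coordinate leaves the algebraic dependencies intact and rescales these vectors, and after a suitable rescaling the leading terms reveal what ordinary derivatives miss. As there are no determinants in this setting, the invariants are ratios, the {\em quasi-Pl\"ucker coordinates}, on which a uniform rescaling acts by conjugation. We use none of the theorems of \cite{Pen18}, but we too rescale by Frobenius and compare leading terms. The ring of skew polynomials has a completion for lowest terms and one for highest terms, and in each of them $\phi_t$ has a normal form. With $\tau$ denoting $y\mapsto y^q$, the picture is as follows.
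\begin{center}
\begin{tikzcd}[row sep=small]
K\{\{T\}\} & K\{T\}\arrow[l,hook']\arrow[r,hook] & K((T^{-1}))\\
\theta & \phi_t=\theta+\tau\arrow[l,mapsto,"\log"']\arrow[r,mapsto,"\beta"] & \tau
\end{tikzcd}
\end{center}
The lower arrows are conjugations. The left side will handle points of bounded height. For points of height about $q^N$ we use the right side, and rescale the fixed data by $\tau^N$ while leaving the moving point alone. In the limit, $\theta$ and $\theta^{q^N}$ become independent, and the Galois group of the second can be applied without disturbing the first. It acts by conjugation on a certain ratio resembling a quasi-Pl\"ucker coordinate, and that action rules out points of large height.

Several other ingredients have a history. Passing to a limit of relations and bounding a degree uniformly near that limit is Habegger's strategy in \cite{Hab09}. Comparing the local heights of limit relations is in the spirit of DeMarco and Mavraki \cite{DM24}. The series $\beta$ and its Galois action are known from work of Yu \cite{Yu03} and Zywina \cite{Zyw13}, and our limit heights are those of globally valued fields \cite{BDHS24}. We prove what we need from these sources.

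After preliminaries in Section \ref{sec:prelim}, we bound heights in terms of the degrees of a circuit polynomial in Section \ref{sec:circuits}. Section \ref{sec:normal} describes the two normal forms. In Section \ref{sec:exceptional} we exclude both kinds of sequences that could contradict the conjecture, and in Section \ref{sec:main} we deduce the theorems. We close with some remarks and a conjecture.

\section{\label{sec:prelim}Preliminaries}
\subsection{Skew series}
Write $q=p^e$, and let $\kappa$ be an algebraically closed field containing $\F_q$. The ring $\kappa\{T\}$ of skew polynomials, with $Tc=c^pT$, acts on each $\kappa$-algebra by $Ty=y^p$. Its left ideals are principal, so submodules of finitely generated free left modules are free of finite rank. It is contained in the ring of power series $\kappa\{\{T\}\}$ and in the skew field $\kappa((T^{-1}))$. On the latter, $\deg$ denotes the degree in $T$.

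Put $\tau:=T^e$, and let $k_\infty:=\F_q((t^{-1}))$ with $|t|=q$. For a vector $\alpha$ over $k_\infty$, put $|\alpha|:=\max_j|\alpha_j|$. We identify $k_\infty$ with $\F_q((\tau^{-1}))\subseteq\kappa((T^{-1}))$ by $t\mapsto\tau$. A series which commutes with $\F_q$ involves only powers of $\tau$, and one which commutes with $\tau$ has its coefficients in $\F_q$. Hence
\begin{equation}\label{eq:central}
k_\infty\text{ is its own centralizer in }\kappa((T^{-1})).
\end{equation}

If $\Phi=\sum_k\tau^{-k}c_k$, then $\Phi^{[m]}$ is the sum of the terms with $k\leq m$. This finite sum acts on perfect fields. Applied to a regular function on a curve, it yields a $q^m$-th root of a regular function. We also call such roots {\em functions}, and extend degrees and orders of vanishing to them by homogeneity.

\subsection{Heights}
Let $\vartheta$ be transcendental over $\kappa$, let $L$ be an algebraic closure of $\kappa(\vartheta)$, and let $G:=\operatorname{Aut}(L/\kappa(\vartheta))$, with its Haar probability measure. A {\em place} of $L$ is a valuation $w$ extending the order of vanishing at a point of the $\vartheta$-line $\mathbb{P}^1(\kappa)$. Put
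$$\|y\|_w:=\max\{0,-w(y)\},\qquad h_L(y):=\sum_w\int_G\|\rho y\|_w\,d\rho,$$
where the sum contains one place above each point of $\mathbb{P}^1(\kappa)$, chosen arbitrarily. This is the Weil height. If $Q\in\kappa[Y_0,Y_1]$ is irreducible and $Q(\vartheta,y)=0$, then
\begin{equation}\label{eq:degree}
h_L(y)=\deg_{Y_0}Q/\deg_{Y_1}Q.
\end{equation}
We have $h_L(y^k)=|k|h_L(y)$ for integers $k$ and $y\neq0$. If $S,S'$ are polynomials over $L$ of degree at most $e_j$ in the $j$-th variable, and $S'(y)\neq0$, then
\begin{equation}\label{eq:quotient}
h_L(S(y)/S'(y))\leq\sum_je_jh_L(y_j)+\sum_ch_L(c),
\end{equation}
where $c$ runs through their coefficients.

Both $\|.\|_w$ and $h_L$ are seminorms on the additive group of $L$. Let $\PP_w$ and $\widehat L$ be the respective Hausdorff completions. We use the same symbol for an element of $L$ and its images. The space $\PP_w$ of {\em polar parts} is ultrametric, and it is a left vector space over $\kappa((T^{-1}))$ with
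$$\|\Phi u\|_w=p^{\deg\Phi}\|u\|_w.$$
Likewise $\widehat L$ is a normed vector space over $k_\infty$, with $h_L(\alpha u)=|\alpha|h_L(u)$.

Extending $\theta$ to a transcendence base, we fix an algebraically closed subfield $K_0\subseteq K$ such that $\theta\notin K_0$ and $K$ is algebraic over $K_0(\theta)$. The above then applies to $K,K_0,\theta$. We write $h:=h_K$, and $h(x):=\sum_jh(x_j)$ for tuples.

\subsection{The Carlitz exponential}
Fix a place $\infty$ of $K$ at which $\theta$ has a pole. Let $\CC$ be the completion, with absolute value $|\theta|=q$, and let $\alpha\mapsto\alpha(\theta)$ be the embedding $k_\infty\rightarrow\CC$ with $t\mapsto\theta$. We recall the following from \cite[Chapter 3]{Gos96}. There is a $\tilde\pi\in\CC^\star$ such that
$$\exp(\xi):=\xi\prod_{0\neq a\in A}\left(1-\frac{\xi}{a(\theta)\tilde\pi}\right)$$
is an entire, surjective, $\F_q$-linear function with $\exp(a(\theta)\xi)=\phi_a(\exp\xi)$. Its kernel is denoted $A\tilde\pi$. Its local inverse $\log\in K\{\{T\}\}$ is a series in $\tau$ all of whose coefficients are nonzero, and $\log\phi_a=a(\theta)\log$.

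Let $\RR:=\{\alpha(\theta)\tilde\pi:\alpha\in k_\infty\}$, a closed and locally compact subgroup of $\CC$. If $\xi$ has least absolute value in its class modulo $A\tilde\pi$, then each factor in the product has absolute value at least $1$. Hence for all $\xi\in\CC$,
\begin{equation}\label{eq:exp}
|\exp\xi|\geq\dist(\xi,A\tilde\pi)\geq\dist(\xi,\RR).
\end{equation}
We refer to \cite{BGR84} for the Weierstrass preparation theorem and for affinoid algebras.

\section{\label{sec:circuits}Heights along circuits}
\subsection{\label{ss:limit}The limit field}
Fix integers $N_i\geq0$ for $i\in\mathbb{N}$, and a nonprincipal ultrafilter on $\mathbb{N}$. For $y=(y_i)$ in the ultrapower of $K$, let
$$h^*(y):=\lim_i q^{-N_i}h(y_i),$$
the limit being taken along the ultrafilter. The elements with $h^*(y)<\infty$ form a field $\Omega\supseteq K$, and those with $h^*(y)=0$ form a subfield. Both are algebraically closed, since the height of a root of a monic polynomial is at most the sum of the heights of its coefficients. The inequality \eqref{eq:quotient} carries over to $h^*$. Rescaling by Frobenius gives an embedding
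$$\sigma:K\rightarrow\Omega,\qquad \sigma(y):=\big(y^{q^{N_i}}\big)_i,\qquad\text{with }h^*(\sigma y)=h(y).$$

Let $\kappa\supseteq\sigma K_0$ be an algebraically closed subfield of $\Omega$ on which $h^*$ vanishes. Put $\vartheta:=\sigma\theta$, so that $h^*(\vartheta)=1$, and let $L\supseteq\sigma K$ be the algebraic closure of $\kappa(\vartheta)$ in $\Omega$.

\subsection{Circuits}
A {\em circuit} is a minimal algebraically dependent family over $\kappa$. It satisfies an irreducible polynomial, unique up to a scalar. The next lemma is a version of the quasi-equivalence of heights, proved by the usual dimension count; compare \cite{Hab17}.

\begin{lemma}\label{lem:circuit}
Let $y_0,\ldots,y_r\in\Omega$ be a circuit, with $r\geq1$, and let its polynomial $Q$ have degree $d_j$ in $Y_j$. Then $$d_0h^*(y_0)\leq r\sum_{j=1}^rd_jh^*(y_j).$$
\end{lemma}
\begin{proof}
Let $k\geq d_0$, put $i_j:=\lfloor rkd_j/d_0\rfloor+1$ for $j\geq1$, and let $\Pi:=\prod_ji_j$. Let $\mathcal{S}$ be the space of values at $y$ of the polynomials over $\kappa$ of degree $<d_0$ in $Y_0$ and $<i_j$ in each other $Y_j$. No such polynomial is a nonzero multiple of $Q$, so $\dim\mathcal{S}=d_0\Pi$. Allowing degree $<k+d_0$ in $Y_0$ and discounting the multiples of $Q$, we find
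$$\dim(\mathcal{S}+y_0^k\mathcal{S})\leq(k+d_0)\Pi-k\prod_j(i_j-d_j)\leq d_0\Pi+k\Pi\sum_j\frac{d_j}{i_j}<2d_0\Pi.$$
So $y_0^k$ is a quotient of two elements of $\mathcal{S}$. By \eqref{eq:quotient}, $kh^*(y_0)\leq d_0h^*(y_0)+\sum_j(i_j-1)h^*(y_j)$. Divide by $k$ and let $k\rightarrow\infty$.
\end{proof}

For $r=1$, symmetry gives $d_0h^*(y_0)=d_1h^*(y_1)$. This has two consequences.
\begin{itemize}
\item[(H1)] $h^*=h_L$ on $L$, by \eqref{eq:degree}.
\item[(H2)] If $C$ is an irreducible curve over $\kappa$ and $x\in C(\Omega)\setminus C(\kappa)$, then $h^*(f(x))/\deg f$ is the same for all nonconstant functions $f$ on $C$ over $\kappa$.
\end{itemize}

\subsection{Pairs of functions}
Let $C$ be an irreducible affine curve over $L$, with normalization $\tilde C$. For nonconstant functions $f,g$ on $C$, put
$$I(f,g):=\sum_{y\in\tilde C(L):\,f(y)=0}\ord_y(f)\,h_L(g(y)).$$

\begin{lemma}\label{lem:pair}
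If $x\in C(\Omega)\setminus C(L)$, then $I(f,g)\leq2\deg(g)\,h^*(f(x))+2\deg(f)\,h^*(g(x))$.
\end{lemma}
\begin{proof}
Both sides are multiplied by $p$ when $f$ or $g$ is replaced by its $p$-th power, so we may assume that $f,g\in L[C]$. Let $Q_0\in L[Y_1,Y_2]$ define the plane curve $(f,g)(C)$, and let $b$ be the degree of $C$ over that curve. Then $Q_0$ has degree $\deg(g)/b$ in $Y_1$ and $\deg(f)/b$ in $Y_2$. The multiplicity of $c$ as a root of the nonzero polynomial $Q_0(0,Y_2)$ is the intersection multiplicity of the plane curve and the line $Y_1=0$ at $(0,c)$. By the projection formula it is at least $b^{-1}\sum_y\ord_y(f)$, summed over the zeros $y$ of $f$ with $g(y)=c$. So the heights of these roots add up to at least $I(f,g)/b$.

Since $x$ is a generic point of $C$ over $L$, the elements $\vartheta,f(x),g(x)$ have transcendence degree $2$ over $\kappa$. Let $Q$ be their irreducible polynomial, with degrees $d_0,d_1,d_2$. Up to a scalar, $Q(\vartheta,Y_1,Y_2)$ is a product of $\nu$ conjugates of $Q_0$, possibly repeated. Hence
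$$d_1=\nu\deg(g)/b,\qquad d_2=\nu\deg(f)/b,\qquad d_0\geq\nu I(f,g)/b.$$
For the last inequality, apply \eqref{eq:degree} to the irreducible factors of $Q(Y_0,0,Y_2)$. If $d_0=0$ there is nothing to prove. Otherwise the three elements form a circuit, and Lemma \ref{lem:circuit} applies.
\end{proof}

\section{\label{sec:normal}Two normal forms}
\subsection{A conjugating series}
Put $\omega_0:=1$, choose $\omega_k\in K$ with $\omega_k-\omega_k^{1/q}=\theta\omega_{k-1}$ for $k\geq1$, and let
$$\beta:=\sum_{k\geq0}\tau^{-k}\omega_k\in K((T^{-1})).$$
By induction, $\|\omega_k\|_w\leq k\|\theta\|_w$ at every place. The recursion gives $\beta^{[m]}\phi_t-\tau\beta^{[m]}=\tau^{-m}\omega_m\theta$, so that $\beta\phi_t=\tau\beta$.

\begin{lemma}\label{lem:beta}
Let $\alpha\in k_\infty$. There are $\varepsilon_m\rightarrow0$, depending only on an upper bound for $|\alpha|$, such that
\begin{equation}\label{eq:tail}
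\|(\alpha\beta)^{[m']}y-(\alpha\beta)^{[m]}y\|_w\leq\varepsilon_m(\|y\|_w+\|\theta\|_w)
\end{equation}
for all $m'\geq m$, all $y\in K$ and all places $w$. The limit $\beta y:=\lim_m\beta^{[m]}y$ exists in $\widehat K$ and in each $\PP_w$, and $(\alpha\beta)^{[m]}y\rightarrow\alpha\beta y$. The map $y\mapsto\beta y$ is additive, and
$$\beta(\phi_ay)=a\,\beta y\quad\text{for }a\in A,\qquad|h(\beta y)-h(y)|\leq1.$$
\end{lemma}
\begin{proof}
If $|\alpha|\leq q^j$, then $\alpha\beta=\sum_k\tau^{-k}c_k$ with $c_k$ in the $\F_q$-span of $\omega_0,\ldots,\omega_{k+j}$. So
$$\|\tau^{-k}c_ky\|_w\leq q^{-k}\big((k+j)\|\theta\|_w+\|y\|_w\big).$$
This gives \eqref{eq:tail}, the corresponding bound $\varepsilon_m(h(y)+1)$ for heights, and the stated convergence. The formula for $\beta^{[m]}\phi_t-\tau\beta^{[m]}$ gives $\beta(\phi_ty)=\tau\beta y$. Finally, take $\alpha=1$ and $j=0$. If $\|y\|_w>\|\theta\|_w$, the term $k=0$ strictly dominates, and $\|\beta^{[m]}y\|_w=\|y\|_w$. Otherwise both norms are at most $\|\theta\|_w$. Summing over places gives the last inequality.
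\end{proof}

Let $U:=1+\tau^{-1}\F_q[[\tau^{-1}]]$. Automorphisms act on series through their coefficients.

\begin{lemma}\label{lem:galois}
There is a continuous surjective homomorphism $\chi:\operatorname{Aut}(K/K_0(\theta))\rightarrow U$ with $\rho(\beta)=\chi(\rho)\beta$.
\end{lemma}
\begin{proof}
As $\rho(\beta)\phi_t=\tau\rho(\beta)$, the series $\chi(\rho):=\rho(\beta)\beta^{-1}$ commutes with $\tau$, and so lies in $U$. It is clear that $\chi$ is a continuous homomorphism. Write $\beta^{-1}=\sum_kc_k\tau^{-k}$. From $\phi_t\beta^{-1}=\beta^{-1}\tau$ we get $c_k^q-c_k=-\theta c_{k-1}$. Hence $c_k$ is separable over $K_0(\theta)$, and $\|c_k\|_\infty=q^{-1}+\cdots+q^{-k}$. This number has denominator $q^k$, so $c_k$ has at least $q^k$ conjugates. But $\rho(c_k)$ is determined by $\chi(\rho)$ modulo $\tau^{-k-1}$, and $U$ has only $q^k$ such classes. So the closed image of $\chi$ meets all of them, for each $k$.
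\end{proof}

Both lemmas hold for any choice of $K,K_0,\theta$. In particular they apply to $L,\kappa,\vartheta$ of Section \ref{ss:limit}, with the series $\sigma(\beta)$.

\subsection{Free curves}
An irreducible curve $C\subseteq K^n$ is {\em free} if $\phi_a$ is nonconstant on $C$ for each nonzero $a\in A^n$. We show that this property extends to coefficients in $k_\infty$, in both normal forms.

\begin{lemma}\label{lem:matrix}
Let $(\psi_{jk})$ be a finite matrix over $\CC\{T\}$ with $n$ rows, such that no nonzero $a\in A^n$ has $\sum_j\phi_{a_j}\psi_{jk}=0$ for all $k$. Let $\alpha\in k_\infty^n$ be nonzero. Then
\begin{enumerate}
\item $\sum_j\alpha_j\beta\psi_{jk}\neq0$ in $\CC((T^{-1}))$ for some $k$; and
\item $\sum_j\alpha_j(\theta)\log\psi_{jk}\neq0$ in $\CC\{\{T\}\}$ for some $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal{B}$ consist of the monomials $cT^i$ with $0\leq i<e$ and $c$ in a fixed $\F_q$-basis of $\CC$. Comparing highest terms shows that $\mathcal{B}$ is a basis of $\CC\{T\}$ as a left $A$-module under $\phi$. Write $\psi_{jk}=\sum_{b\in\mathcal{B}}\phi_{m_{jkb}}b$. By assumption the matrix $(m_{jkb})$, with rows indexed by $j$, has rank $n$ over $A$, and hence over $k_\infty$. So for some $k$, the elements $\lambda_b:=\sum_j\alpha_jm_{jkb}$ are not all zero.

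The sum in (1) equals $\sum_b\lambda_b\beta b$. Its highest terms cannot cancel, as the elements $c$ are independent over $\F_q$. The sum in (2) equals $\sum_b\lambda_b(\theta)\log b$. If it vanished, then $\sum_c\lambda_{cT^i}(\theta)c^{q^\nu}=0$ for all $i$ and all $\nu\geq0$, because $\log$ has nonzero coefficients. The Moore determinant of $\F_q$-independent elements is nonzero, so all $\lambda_b$ would vanish.
\end{proof}

Let $C$ be free, with coordinate functions $X_1,\ldots,X_n$ and normalization $\tilde C$. For each point $P$ at infinity of $\tilde C$, fix a rational function $z_P$ with a simple pole at $P$. The polar part of $X_j$ at $P$ can be written uniquely as $\sum_r\psi_{jPr}(z_P^r)$, where $\psi_{jPr}\in K\{T\}$ and $r$ runs through positive integers prime to $p$. For $\alpha\in k_\infty^n$, define
$$\Phi_{Pr}(\alpha):=\sum_j\alpha_j\beta\psi_{jPr},\qquad d_P(\alpha):=\max_r\,r\,p^{\deg\Phi_{Pr}(\alpha)},\qquad F_{\alpha,m}:=\sum_j(\alpha_j\beta)^{[m]}X_j,$$
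where $p^{\deg0}:=0$.

\begin{lemma}\label{lem:pole}
Let $C$ be free and let $\alpha\in k_\infty^n$ be nonzero. Then $d_P(\alpha)>0$ for some $P$. At each such $P$, the function $F_{\alpha,m}$ has a pole of order $d_P(\alpha)$ for all large $m$. The degrees of the $F_{\alpha,m}$ are bounded.
\end{lemma}
\begin{proof}
A function without poles is constant, so the matrix $(\psi_{jPr})$, with columns $(P,r)$, satisfies the hypothesis of Lemma \ref{lem:matrix}. This gives the first claim. The polar part of $F_{\alpha,m}$ at $P$ is $\sum_r\Phi_{Pr,m}(z_P^r)$, where
$$\Phi_{Pr,m}:=\sum_j(\alpha_j\beta)^{[m]}\psi_{jPr}\longrightarrow\Phi_{Pr}(\alpha)\quad\text{in }K((T^{-1})).$$
Different $r$ contribute different powers of $z_P$, and the other claims follow.
\end{proof}

The corresponding statement for $\log$ is of Ax--Lindemann type; see \cite{Kow14} for results of this kind in characteristic $p$. As in \cite{Pen18}, the proof removes powers of Frobenius before differentiating.

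\begin{lemma}\label{lem:log}
Let $C$ be free, let $y_0\in\tilde C(\CC)$, and let $s$ be a local parameter at $y_0$. Then for each nonzero $\alpha\in k_\infty^n$, the series $\sum_j\alpha_j(\theta)\log(X_j-X_j(y_0))\in\CC[[s]]$ is nonzero.
\end{lemma}
\begin{proof}
Let $r_0$ bound the indices $r$ with some $\psi_{jPr}\neq0$. Let $\mathcal{M}$ be the left $\CC\{T\}$-module of those $f\in\CC[\tilde C]$ with $f(y_0)=0$ whose polar parts involve only indices $r\leq r_0$. Taking polar parts embeds $\mathcal{M}$ in a finitely generated free module, so $\mathcal{M}$ has a finite basis $(f_k)$. If $\sum_kc_k\,df_k=0$ with $c_k\in\CC$, then $\sum_kc_kf_k=f^p$ for some rational function $f$. Then $f\in\mathcal{M}$, so each $c_k$ lies in $T\,\CC\{T\}$ and is zero. Thus the $df_k$ are linearly independent over $\CC$.

Write $X_j-X_j(y_0)=\sum_k\psi_{jk}f_k$. The series in question is $\sum_k\Lambda_kf_k$, where $\Lambda_k:=\sum_j\alpha_j(\theta)\log\psi_{jk}$. As $C$ is free, Lemma \ref{lem:matrix} shows that some $\Lambda_k\neq0$. Write $\Lambda_k=T^\nu\Lambda'_k$ with a common $\nu$ as large as possible. The differential of $\sum_k\Lambda'_kf_k$ is a nontrivial linear combination of the $df_k$. So this series is nonzero, and so is its $p^\nu$-th power.
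\end{proof}

\section{\label{sec:exceptional}Exceptional sequences}
Throughout this section, $C\subseteq K^n$ is a free curve and $\gamma\in K^l$ is a fixed tuple, possibly empty. For $\alpha\in k_\infty^n$ and $x\in K^n$ we abbreviate $\alpha\beta x:=\sum_j\alpha_j\beta x_j\in\widehat K$.

An {\em exceptional sequence} consists of distinct points $x_i\in C(K)$, integers $N_i\geq0$, and a two-dimensional subspace $V\subseteq k_\infty^n\times k_\infty^l$, such that
\begin{itemize}
\item[(E0)] the projection $V\rightarrow k_\infty^n$ is injective;
\item[(E1)] $h(\alpha\beta x_i-\tau^{N_i}\mu\beta\gamma)=o(q^{N_i})$ as $i\rightarrow\infty$, for each $(\alpha,\mu)\in V$;
\item[(E2)] either all $N_i=0$ and $h(x_i)$ is bounded, or $N_i\rightarrow\infty$ and $q^{N_i}\leq h(x_i)<q^{N_i+1}$.
\end{itemize}
We say that the sequence has {\em bounded height} or {\em large height}, according to the alternative in (E2). In both cases we form $\Omega$ from the $N_i$, and obtain a point $x:=(x_i)\in C(\Omega)\setminus C(K)$.

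\subsection{Bounded height}
\begin{lemma}\label{lem:bounded}
There is no exceptional sequence of bounded height.
\end{lemma}
\begin{proof}
Suppose there is one. Take $\kappa=K_0$, so that $L=K$. For $v=(\alpha,\mu)\in V$ and $M\geq0$, let $(a,b)\in A^n\times A^l$ be the polynomial part of $t^Mv$, and put
$$f_{v,M}:=\phi_a(X)-\phi_b(\gamma).$$
Then $\deg f_{v,M}=O(q^M)$, and $f_{v,M}$ is nonconstant if $v\neq0$ and $M$ is large. Since $|(a,b)-t^Mv|<1$, Lemma \ref{lem:beta} and (E1) give
\begin{equation}\label{eq:small}
\limsup_i h(f_{v,M}(x_i))=O(1),\quad\text{uniformly in }M.
\end{equation}
By Lemma \ref{lem:pair}, for any nonzero $v,v'\in V$ we therefore have
\begin{equation}\label{eq:upper}
I(f_{v,M},f_{v',M})=O(q^M).
\end{equation}
We will find $v,v'$ for which the left side grows like $q^{2M}$.

Let $G_0\subseteq G$ be an open subgroup fixing $\gamma$ and a field of definition of $\tilde C\rightarrow C$. Choose $\lambda\in\CC^l$ with $\exp\lambda=\gamma$, coordinatewise, and put
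$$\mathcal{C}:=\{\xi\in\CC^n:\exp\xi\in C(\CC)\},\qquad\ell_v(\xi):=\alpha(\theta)\cdot\xi-\mu(\theta)\cdot\lambda.$$
We have $f_{v,M}(\exp\xi)=\exp(\theta^M\ell_{v,M}(\xi))$ for affine functions $\ell_{v,M}$ which tend to $\ell_v$ uniformly on bounded sets. Through each $\xi_0\in\mathcal{C}$ passes an analytic disc $s\mapsto\xi_0+\log(X-X(y_0))$ in $\mathcal{C}$, where $y_0\in\tilde C(\CC)$ lies over $\exp\xi_0$ and $s$ is a small local parameter at $y_0$. By Lemma \ref{lem:log} and (E0), $\ell_v$ is nonconstant on this disc if $v\neq0$.

We first show that for each $v\in V$ there is a $\xi_0\in\mathcal{C}$ with $\ell_v(\xi_0)\in\RR$. By \eqref{eq:small}, for each $M$ there is an $i$ with $h(x_i)+h(f_{v,M}(x_i))=O(1)$. Averaging over $G_0$, we find a conjugate $y_M\in C(K)$ of $x_i$ such that $y_M$ and $f_{v,M}(y_M)$ are bounded at $\infty$, independently of $M$. By \eqref{eq:exp}, we can write $y_M=\exp\xi_M$ with all $\xi_M$ in a fixed closed polydisc, and $\dist(\ell_v(\xi_M),\RR)\rightarrow0$. As $\RR$ is locally compact, a subsequence of $\ell_v(\xi_M)$ tends to some $c\in\RR$. The part of $\mathcal{C}$ in the polydisc is an affinoid. If $\ell_v-c$ had no zero on it, this function would be a unit, and hence bounded away from $0$. So $\xi_0$ exists.

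Next, we show that there are $\xi_1\in\mathcal{C}$ and nonzero $v,v'\in V$ with
\begin{equation}\label{eq:separate}
\ell_v(\xi_1)\in\RR,\qquad\ell_{v'}(\xi_1)\notin\RR.
\end{equation}
If not, then at each point of $\mathcal{C}$ where one $\ell_v$ with $v\neq0$ takes a value in $\RR$, all of them do. Consider a disc through a point $\xi_0$ as above, and the series $\ell^0_v(s):=\ell_v(\xi(s))-\ell_v(\xi_0)$. For $v\neq0$, it has a finite order $n_v\geq1$, and it takes all sufficiently small values near $s=0$. Let $v,v'$ be a basis of $V$.

Suppose $n_v=n_{v'}$. Take $s_j\rightarrow0$ with $\ell^0_v(s_j)\in\RR\setminus\{0\}$. The ratios $\ell^0_{v'}(s_j)/\ell^0_v(s_j)$ lie in the image of $k_\infty$, and so does their limit, which is the ratio of the lowest coefficients. Subtracting a multiple of $v$ from $v'$ therefore raises $n_{v'}$. So we may assume that $n_v<n_{v'}$. Now take $s_j\rightarrow0$ with $\ell^0_{v'}(s_j)=\theta^{-j}\tilde\pi$. For large $j$,
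$$|\ell^0_v(s_{j+1})/\ell^0_v(s_j)|=q^{-n_v/n_{v'}}.$$
This is not an integer power of $q$, although both values lie in $\RR$. The contradiction proves \eqref{eq:separate}.

Take a closed disc $\DD$ through $\xi_1$ so small that $\dist(\ell_{v'},\RR)>\delta$ on $\DD$, for some $\delta>0$. The function $\ell_v$ maps $\DD$ onto a disc $\DD'$ of positive radius with center in $\RR$. For large $M$, the function $\ell_{v,M}$ also maps $\DD$ onto $\DD'$, and $\dist(\ell_{v',M},\RR)>\delta$ on $\DD$. The disc $\DD'$ contains at least $c'q^M$ points of $\theta^{-M}A\tilde\pi$, with $c'>0$ independent of $M$. Their preimages give at least $c'q^M$ zeros $y\in\tilde C(K)$ of $f_{v,M}$.

Fix $j$ with $q^j\delta>q$. At each of these zeros, $\|\exp(\theta^j\ell_{v',M})\|_\infty>1$ by \eqref{eq:exp}. On elements of norm greater than $1$, $\phi_t$ multiplies $\|.\|_\infty$ by $q$. Hence $\|f_{v',M}(y)\|_\infty\geq q^{M-j}$. Since $G_0$ permutes the zeros of $f_{v,M}$, it follows that
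$$I(f_{v,M},f_{v',M})\geq\operatorname{vol}(G_0)\,c'q^{2M-j},$$
contradicting \eqref{eq:upper}.
\end{proof}

\subsection{Large height}
\begin{lemma}\label{lem:large}
There is no exceptional sequence of large height.
\end{lemma}
\begin{proof}
Suppose there is one. Take $\kappa:=\{y\in\Omega:h^*(y)=0\}$. Now $K\subseteq\kappa$, so that $C$ and $\beta$ are defined over $\kappa$, whereas $\vartheta=\sigma\theta$ is transcendental over $\kappa$. By (E2) some coordinate of $x$ has positive height $h^*$. For $v=(\alpha,\mu)\in V$, put
$$u_{v,m}:=\sum_k(\mu_k\sigma(\beta))^{[m]}\sigma\gamma_k\in L,\qquad f_{v,m}:=F_{\alpha,m}-u_{v,m}.$$
The element $u_{v,m}$ is the image under $\sigma$ of $\sum_k(\mu_k\beta)^{[m]}\gamma_k$. So (E1), (E2), and \eqref{eq:tail} give
\begin{equation}\label{eq:vanish}
h^*(f_{v,m}(x))\rightarrow0\quad\text{as }m\rightarrow\infty.
\end{equation}

{\em A place and its Galois action.} Let $v\neq0$. By Lemma \ref{lem:pole} and (H2), $h^*(F_{\alpha,m}(x))$ is bounded away from $0$ for large $m$. By \eqref{eq:vanish} and (H1), so is $h_L(u_{v,m})$. The poles of the $u_{v,m}$ lie above a fixed finite subset of $\mathbb{P}^1(\kappa)$, and by \eqref{eq:tail} this sequence converges uniformly in the place. So there is a place $w$ of $L$ at which the $k_\infty$-linear map
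$$V\rightarrow\PP_w,\qquad v\mapsto u_v:=\lim_mu_{v,m}$$
is not zero. Fix $w$, and write $\|.\|:=\|.\|_w$.

Choose a nonzero $v'=(\alpha',\mu')\in V$, in the kernel of this map if the kernel is nonzero. Choose $P$ with $d_P(\alpha')>0$, and let $r$ be the largest index such that $\Phi_{Pr}$ is not identically zero on $V$. Complete $v'$ to a basis by a vector $v=(\alpha,\mu)$ with $\Phi_{Pr}(\alpha)\neq0$. Abbreviate
$$\Phi:=\Phi_{Pr}(\alpha),\quad\Phi':=\Phi_{Pr}(\alpha'),\quad u:=u_v,\quad u':=u_{v'},\quad f_m:=f_{v,m},\quad g_m:=f_{v',m}.$$
Then $u\neq0$, and either $u'=0$ or $u,u'$ are independent over $k_\infty$. Put $c:=\|u\|/d_P(\alpha)>0$ and $k:=\deg\Phi$.

Let $G_0\subseteq G=\operatorname{Aut}(L/\kappa(\vartheta))$ be an open subgroup which fixes $\sigma\gamma$, and which also fixes $x$ if $x\in C(L)$. By Lemma \ref{lem:galois} applied to $\sigma(\beta)$, we have $\chi(G_0)\supseteq1+\mathfrak{a}$ for an ideal $\mathfrak{a}=\tau^{-j}\F_q[[\tau^{-1}]]$. We take $j\geq1$ so large that $q^{-j}\|u\|<p^kc/2$. Let $G_1:=G_0\cap\chi^{-1}(1+\mathfrak{a})$. For $\rho\in G_1$, write $\eta:=\chi(\rho)-1$; this is uniformly distributed in $\mathfrak{a}$. By \eqref{eq:tail},
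\begin{equation}\label{eq:homothety}
\rho u_{v,m}=u+\eta u+o(1),\qquad\rho u_{v',m}=u'+\eta u'+o(1).
\end{equation}
Here and below, $o(1)$ is an element of $\PP_w$ whose norm tends to $0$ as $m\rightarrow\infty$, uniformly in $\rho$ and in any other variables. Note that $\rho$ fixes the coefficients of $F_{\alpha,m}$ and $F_{\alpha',m}$.

We will use the following observation. If $J:\mathfrak{a}\rightarrow\PP_w$ is continuous and additive and $\|J(\eta_0)\|=\delta>0$, then for any $y\in\PP_w$,
\begin{equation}\label{eq:half}
\|y+J(\eta)\|\geq\delta\quad\text{on at least half of }\mathfrak{a}.
\end{equation}
Indeed, the inequality cannot fail at both $\eta$ and $\eta+\eta_0$.

{\em The case $x\in C(L)$.} By \eqref{eq:homothety}, we have $\rho(f_m(x))=f_m(x)-\eta u+o(1)$ for $\rho\in G_1$. Applying \eqref{eq:half} to $J(\eta)=-\eta u$ shows that $h_L(f_m(x))$ is bounded away from $0$. This contradicts \eqref{eq:vanish} and (H1).

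{\em The case $x\notin C(L)$.} By Lemma \ref{lem:pair}, \eqref{eq:vanish}, and the bound on the degrees in Lemma \ref{lem:pole}, we have $I(f_m,g_m)\rightarrow0$. Let $f_m^\rho,g_m^\rho$ arise by applying $\rho$ to the coefficients. As $\rho$ maps the zeros of $f_m$ to those of $f_m^\rho$,
\begin{equation}\label{eq:average}
I(f_m,g_m)\geq\int_{G_1}\ \sum_{y:\,f_m^\rho(y)=0}\ord_y(f_m^\rho)\,\|g_m^\rho(y)\|\,d\rho.
\end{equation}
It suffices to bound this integral away from $0$.

The points of $\tilde C$ which reduce to $P$ at $w$ are parametrized by $z:=z_P$, subject to $\|z\|>0$. For large $m$, we have $\|F_{\alpha,m}\|=d_P(\alpha)\|z\|$ at these points, and $F_{\alpha,m}$ takes every value of positive norm there. So $f_m$ has a zero $y_0$ among them, whose coordinate $z_0$ has $\|z_0\|=c$. Consider the closed disc $\DD$ given by
$$z=z_0(1+\Delta z_0^{-r})^{1/r},\qquad\|\Delta\|\leq c/2.$$
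This is well-defined as $p\nmid r$. On $\DD$ we have $\|z\|=c$ and $z^r-z_0^r=\Delta$, while $\|z^{r'}-z_0^{r'}\|=0$ for $0<r'<r$. For $r'>r$, the series $\Phi_{Pr',m}$ tend to $0$ for both $\alpha$ and $\alpha'$, by the choice of $r$. Hence for the point $y\in\DD$ with parameter $\Delta$,
$$F_{\alpha,m}(y)=F_{\alpha,m}(y_0)+\Phi\Delta+o(1),\qquad F_{\alpha',m}(y)=F_{\alpha',m}(y_0)+\Phi'\Delta+o(1).$$
Together with \eqref{eq:homothety}, this gives
\begin{equation}\label{eq:linear}
f_m^\rho(y)=\Phi\Delta-\eta u+o(1),\qquad g_m^\rho(y)=g_m(y_0)+\Phi'\Delta-\eta u'+o(1).
\end{equation}

Let $c_0T^k$ be the highest term of $\Phi$. By the choice of $\mathfrak{a}$, for large $m$ the supremum of $\|f_m^\rho-c_0\Delta^{p^k}\|$ on $\DD$ is less than $p^kc/2$, which is the supremum of $\|c_0\Delta^{p^k}\|$. By Weierstrass preparation applied to $(f_m^\rho)^{q^m}$, the zeros of $f_m^\rho$ in $\DD$ have total order $p^k$. At each of these zeros, eliminating $\Delta$ from \eqref{eq:linear} yields
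$$g_m^\rho(y)=g_m(y_0)+J(\eta)+o(1),\qquad\text{where }J(\eta):=R\eta u-\eta u',\quad R:=\Phi'\Phi^{-1}.$$
The ratio $R\in\kappa((T^{-1}))$ is the one mentioned in the introduction. If $J\neq0$, then by \eqref{eq:half} the integral in \eqref{eq:average} is at least $\operatorname{vol}(G_1)p^k\delta/2$ for all large $m$, with $\delta>0$ independent of $m$.

If $J=0$, then $\eta^{-1}R\eta\,u=u'$ for all nonzero $\eta\in\mathfrak{a}$. Since $u$ is a nonzero vector over the skew field $\kappa((T^{-1}))$, the conjugate $\eta^{-1}R\eta$ does not depend on $\eta$. So $R$ commutes with all quotients of nonzero elements of $\mathfrak{a}$, that is, with $k_\infty$. By \eqref{eq:central}, $R\in k_\infty$. Then $u'=Ru$, which forces $u'=0$ by the choice of the basis. Hence
$$g_m^\rho(y)=F_{\alpha',m}(y_0)+o(1)$$
at each of our zeros, and this has norm $d_P(\alpha')c>0$ for large $m$. So the integral in \eqref{eq:average} is again bounded away from $0$, as required.
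\end{proof}

\section{\label{sec:main}Unlikely intersections}
\begin{theorem}\label{thm:height}
Let $C\subseteq K^n$ be a free curve, let $\gamma\in K^l$, and let $\Xi\subseteq\widehat K$ be the $k_\infty$-span of $\beta\gamma_1,\ldots,\beta\gamma_l$. There is an $\varepsilon>0$ such that for all but finitely many $x\in C(K)$, each two-dimensional subspace of $k_\infty^n$ contains a nonzero $\alpha$ with
$$\inf_{\xi\in\Xi}h(\alpha\beta x-\xi)\geq\varepsilon|\alpha|(h(x)+1).$$
\end{theorem}
\begin{proof}
Omitting some coordinates of $\g{}amma$ if necessary, we may assume that the $\beta\gamma_k$ form a basis of $\Xi$. If the theorem fails, there are distinct points $x_i\in C(K)$ and two-dimensional subspaces $V_i$ on which the opposite inequality holds with $\varepsilon=1/i$. Passing to a subsequence, we can choose $N_i$ satisfying (E2). Then $h(x_i)+1=O(q^{N_i})$.

By choosing a largest Pl\"ucker coordinate, we find a basis $\alpha_i,\alpha_i'$ of $V_i$ with entries of absolute value at most $1$, which restricts to the identity matrix in two positions. We may assume that these positions do not depend on $i$. By Lemma \ref{lem:beta}, $h(\alpha_i\beta x_i)=O(q^{N_i})$. All norms on the finite-dimensional space $\Xi$ are equivalent, so there are bounded $\mu_i\in k_\infty^l$ with
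$$h(\alpha_i\beta x_i-\tau^{N_i}\mu_i\beta\gamma)=o(q^{N_i}),$$
and likewise $\mu_i'$ for $\alpha_i'$. As $k_\infty$ is locally compact, we may assume that $(\alpha_i,\mu_i)$ and $(\alpha_i',\mu_i')$ converge. Replacing them by their limits changes these heights by $o(q^{N_i})$. The limits therefore span a space $V$ satisfying (E1), and (E0) holds because of the identity submatrix. This contradicts Lemma \ref{lem:bounded} or Lemma \ref{lem:large}.
\end{proof}

An $A$-submodule $\Gamma$ of the Carlitz module has {\em finite rank} if $\Gamma\otimes_A\F_q(t)$ is finite-dimensional.

\begin{theorem}\label{thm:gamma}
Let $C\subseteq K^n$ be a free curve, and let $\Gamma\subseteq K$ be a submodule of finite rank. Then there are only finitely many $x\in C(K)$ for which $\{a\in A^n:\phi_a(x)\in\Gamma\}$ has rank at least $2$.
\end{theorem}
\begin{proof}
Let $\gamma_1,\ldots,\gamma_l\in\Gamma$ span $\Gamma\otimes_A\F_q(t)$. By Lemma \ref{lem:beta}, $\beta\Gamma\subseteq\Xi$. So if $\phi_a(x),\phi_{a'}(x)\in\Gamma$ for independent $a,a'$, then $\alpha\beta x\in\Xi$ for all $\alpha\in k_\infty a+k_\infty a'$. Such an $x$ is one of the finitely many exceptions in Theorem \ref{thm:height}.
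\end{proof}

\begin{theorem}\label{thm:BM}
Let $n\geq2$, and let $C\subseteq K^n$ be an irreducible curve. The following are equivalent.
\begin{enumerate}
\item No nonzero $a\in A^n$ is a relation of all points of $C$.
\item Only finitely many points of $C$ have two linearly independent relations.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (1). Let $W$ be the module of those $a\in A^n$ for which $\phi_a$ is constant on $C$. If $ba\in W$ for a nonzero $b\in A$, then $\phi_a$ takes finitely many values on $C$, and so $a\in W$. Hence $W$ is a direct summand of $A^n$. After a change of coordinates in $\mathrm{GL}_n(A)$, we have $C=C'\times\{\gamma\}$, where $C'\subseteq K^{n'}$ is free and $\gamma\in K^{n-n'}$. By (1), $\gamma$ has no nonzero relation. So two independent relations of a point $(x,\gamma)$ restrict to independent vectors $a,a'\in A^{n'}$, and $\phi_a(x),\phi_{a'}(x)$ lie in the module generated by the coordinates of $\gamma$. Now (2) follows from Theorem \ref{thm:gamma}.

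Conversely, suppose that $a\neq0$ is a relation of all points of $C$. A coordinate $X_j$ that is nonconstant on $C$ takes all but finitely many values in $K$, and hence takes a torsion value at infinitely many points. Each of these has a nonzero relation supported on $\{j\}$. This relation is independent of $a$, since otherwise $X_j$ would be constant.
\end{proof}

\subsection*{Example}
Let $r_1,\ldots,r_n$ be distinct integers prime to $p$, and let $C$ be the closure of $\{(y^{r_1},\ldots,y^{r_n}):y\neq0\}$. The monomials $y^{r_jq^k}$ are pairwise distinct, so $C$ is free. Hence there are only finitely many $y\in K^\star$ for which the powers $y^{r_j}$ generate a Carlitz module of rank at most $n-2$.

\section{Final remarks}
\subsection{The role of the Galois action}
The map $\beta$ turns the Carlitz action into the action $t\mapsto\tau$ of Frobenius, for which the analogue of Theorem \ref{thm:gamma} is false. If $r>1$ is prime to $p$, the curve $X_2=X_1^r$ is free for the Frobenius action, but it contains all the points $(\theta^{q^N},\theta^{rq^N})$. These have large height, and their coordinates lie in a module of rank $2$. What separates the two actions in Lemma \ref{lem:large} is that $\beta$ has many Galois conjugates.

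\subsection{Effectivity}
The proof uses compactness and an ultrafilter. It gives no explicit value for $\varepsilon$ in Theorem \ref{thm:height}, and no bound on the number of points in Theorem \ref{thm:BM}.

\subsection{Higher rank}
We have treated only the Carlitz module. A Drinfeld module of any rank can be conjugated to a power of $\tau$, and Section \ref{sec:circuits} does not refer to the module at all. The proof of \eqref{eq:separate}, however, uses that $\RR$ is one-dimensional over $k_\infty$. We expect that this is only a limitation of the argument.

\begin{conjecture}
Theorem \ref{thm:BM} holds for each Drinfeld $A$-module of generic characteristic over $K$, when relations are taken with coefficients in its endomorphism ring.
\end{conjecture}

\end{document}
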